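\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}

\def\dd{\hbox{-}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcounter{claimno}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{claimno}\noindent(\theclaimno) \emph{#1}\par\medskip}

\title[Long holes in triangle-free graphs]{Long holes in triangle-free graphs: a quasi-polynomial bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
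A \emph{hole} is an induced cycle of length at least four. Triangle-free graphs with no hole of length more than $\ell$ have bounded chromatic number, but the known proofs give bounds that grow faster than exponentially in $\ell$. We prove the quasi-polynomial bound $2^{(\log \ell)^{C}}$, where $C$ is an absolute constant. Equivalently, every triangle-free graph of chromatic number $t\geq 3$ has a hole of length at least $2^{(\log t)^{1/C}}$. Whether a polynomial bound holds is left open.
\end{abstract}

\maketitle

\section{Introduction}

We write $\NN$ for the positive integers and $[n]$ for $\{1,\ldots,n\}$. Logarithms have base two, and graphs are finite and simple. For a vertex $v$ of a graph $G$, its set of neighbors is $N(v)$, and $N[v]=N(v)\cup\{v\}$. For $X\subseteq V(G)$, we abbreviate $\chi(G[X])$ to $\chi(X)$. Two sets of vertices are \emph{complete} if they are disjoint and all edges between them are present, and \emph{anticomplete} if they are disjoint and no edge joins them. A \emph{path} always means an induced path, and is identified with its vertex set. A \emph{hole} is an induced cycle of length at least four.

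Gy\'arf\'as \cite{gyarfas} showed that every triangle-free graph of chromatic number $t$ has a path on $t$ vertices. The analogous question for cycles is much harder:

\begin{problem}\label{prb:main}
How long a hole must a triangle-free graph of chromatic number $t$ contain?
\end{problem}

That the answer tends to infinity is a case of a conjecture of Gy\'arf\'as \cite{gyarfas}. It was proved by Scott and Seymour \cite{SSIV}, and for every bound on the clique number by Chudnovsky, Scott and Seymour \cite{CSSIII}. These proofs apply Ramsey's theorem repeatedly, and the holes they produce are extremely short in terms of $t$. For instance, the argument in \cite{SSIV} needs chromatic number more than doubly exponential in $\ell$ to find a hole of length $\ell$.

In the other direction, Kim's Ramsey graphs \cite{kim} have no hole longer than $O(t\log t)$. Aravind, Cambie, Cames van Batenburg, de Joannis de Verclos, Kang and Patel \cite{aravind} conjectured that this is the right order of magnitude, slightly strengthening a conjecture of Ho\`ang and McDiarmid \cite[Conjecture 7]{HM}. They verified their conjecture for regular graphs of girth at least $5$ and for all graphs of girth at least $21$. For general triangle-free graphs, to our knowledge, no lower bound growing faster than $\log t$ was known. We prove:

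\begin{theorem}\label{thm:main}
There is a constant $C\in\NN$ such that for every integer $\ell\geq 4$, every triangle-free graph $G$ with no hole of length more than $\ell$ satisfies $\chi(G)\leq 2^{(\log \ell)^{C}}$.
\end{theorem}

Taking $\ell$ to be the length of a longest hole gives:

\begin{corollary}\label{cor:main}
There is a constant $\varepsilon>0$ such that every triangle-free graph of chromatic number $t\geq 3$ has a hole of length at least $2^{(\log t)^{\varepsilon}}$.
\end{corollary}

This is not a full solution of Problem~\ref{prb:main}. We do not prove either of the conjectures above, nor a bound of the form $t^{\varepsilon}$, and our value of $C$ is very large.

The proof passes through a sequence of nested second neighborhoods, as in \cite{CSSIII,SSIV}. The notions of multicover and tick, and the division into ``hit'' and ``missed'' covers, are adapted from those papers. Each passage costs a factor in the chromatic number, so we cannot afford one passage for each vertex of the hole. Instead, we repeatedly join two anticomplete paths found in the same set. This doubles the length, and so a polylogarithmic number of passages is enough.

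Section~\ref{sec:samples} provides anticomplete pairs of paths. Section~\ref{sec:joints} finds a multicover of any constant size at quasi-polynomial cost. Section~\ref{sec:ticks} attaches a multicover to the covers outside it, and Section~\ref{sec:spans} performs the doubling. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:end}.

\section{Samples}\label{sec:samples}

From now on, we fix an integer $\ell\geq 4$ and a non-null triangle-free graph $G$ with no hole of length more than $\ell$, and we put
$$s=\lceil \log \ell\rceil\geq 2.$$
No constant will depend on $\ell$ or $G$. We often use without comment that $N(v)$ is stable for every vertex $v$.

A family $\cP$ of subsets of $V(G)$ is \emph{$b$-robust} if for every $X\subseteq V(G)$ with $\chi(X)\leq b$, some member of $\cP$ is disjoint from $X$. The aim of this section is:

\begin{theorem}\label{thm:thin}
There is a constant $c_1\in\NN$ with the following property. Let $h\geq \ell$, and let $\cP$ be an $h^{c_1}$-robust family of sets of size at most $h$. Then there is a probability distribution on $\cP$ under which, for every $v\in V(G)$, the random set meets $N[v]$ with probability at most $1/h$.
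\end{theorem}

The proof uses VC-dimension, which was applied to the coloring of triangle-free graphs by {\L}uczak and Thomass\'e \cite{LT} and by Bousquet and Thomass\'e \cite{BT}. A family of sets \emph{shatters} $X$ if every subset of $X$ is the intersection of $X$ with a member of the family.

\begin{theorem}[Vapnik and Chervonenkis \cite{VC}]\label{thm:vc}
Let $d\in\NN$ and $0<\varepsilon\leq 1/2$. Let $\mathcal F$ be a family of subsets of a finite set $V$ that shatters no set of size $d+1$, and let $\mu$ be a probability distribution on $V$. Then there is a non-empty multiset $Y$ of $O((d/\varepsilon)^3)$ points in the support of $\mu$ such that $|Y\cap F|/|Y|$ is within $\varepsilon$ of $\mu(F)$ for every $F\in\mathcal F$.
\end{theorem}

\begin{lemma}\label{lem:sample}
Let $\mu$ be a probability distribution on $V(G)$ and let $0<\varepsilon\leq 1/2$. Then there is a non-empty multiset $Y$ of $O((\ell/\varepsilon)^3)$ vertices in the support of $\mu$ such that $|Y\cap N(v)|/|Y|$ is within $\varepsilon$ of $\mu(N(v))$ for every $v\in V(G)$.
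\end{lemma}

\begin{proof}
By Theorem~\ref{thm:vc}, it is enough to show that the neighborhoods shatter no set $X=\{x_0,\ldots,x_\ell\}$ of size $\ell+1$. Suppose they do. Then $X$ lies in a neighborhood, so it is stable. For $i\in[\ell]$, choose $y_i$ with $N(y_i)\cap X=\{x_0,x_i,x_{i+1}\}$, where $x_{\ell+1}=x_1$. The vertices $y_i$ are distinct and lie outside $X$. They are pairwise non-adjacent, being neighbors of $x_0$. Thus $x_1\dd y_1\dd x_2\dd \cdots\dd x_\ell\dd y_\ell\dd x_1$ is a hole of length $2\ell$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Suppose there is no such distribution. By the minimax theorem, there is a distribution $\mu$ on $V(G)$ with $\mu(\bigcup_{x\in P}N[x])>1/h$ for every $P\in\cP$. So every member of $\cP$ meets
$$X=\{x\in V(G):\mu(N[x])>h^{-2}\}.$$
Take $Y$ from Lemma~\ref{lem:sample} with $\varepsilon=h^{-2}/2$. At most $2h^2$ vertices have measure at least $\varepsilon$. Every other vertex $x\in X$ has $\mu(N(x))>\varepsilon$, and hence has a neighbor in $Y$. Therefore $\chi(X)\leq 2h^2+|Y|=O(h^9)$. For a suitable $c_1$, this contradicts the robustness of $\cP$.
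\end{proof}

We mostly use Theorem~\ref{thm:thin} with $h=10^{s+2}$. Put
$$\beta=10^{(s+2)c_1}=\ell^{O(1)}.$$
For an integer $m\geq 0$, a path is \emph{$m$-sized} if it has at least $2^m$ and at most $10^{m+1}$ vertices. For $Q\subseteq V(G)$, a family $\cP$ of paths is \emph{$Q$-rich} if each member meets $Q$ and has at most $10^{s+1}$ vertices, and $\{P\cap Q:P\in\cP\}$ is $\beta$-robust. For each such $\cP$ and $Q$, Theorem~\ref{thm:thin} lets us fix a distribution on $\cP$ under which $P\cap Q$ meets any given $N[v]$ with probability at most $10^{-s-2}$. A \emph{random member} of $\cP$ is drawn from this distribution.

\begin{lemma}\label{lem:pair}
Let $P,P'$ be independent random members of $Q$-rich families $\cP,\cP'$. With probability at least $4/5$, the set $P\cap Q$ is anticomplete to $P'$ and the set $P'\cap Q$ is anticomplete to $P$. In particular, if all members of $\cP\cup\cP'$ lie in the union of $Q$ and one stable set, then some member of $\cP$ is anticomplete to some member of $\cP'$.
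\end{lemma}

\begin{proof}
Each of the two events fails with probability at most $10^{s+1}\cdot 10^{-s-2}$. For the last assertion, take $P,P'$ for which both events hold. No edge joins $P\setminus Q$ to $P'\setminus Q$. Every vertex of $P\setminus Q$ has a neighbor in $P\cap Q$, and so is not in $P'$. Hence $P$ and $P'$ are anticomplete.
\end{proof}

\section{Joints}\label{sec:joints}

A \emph{system} $\cS=(Q;(A_i)_{i\in I})$ consists of pairwise disjoint subsets of $V(G)$ such that $Q\neq\varnothing$, each $A_i$ is stable, and every vertex of $Q$ has a neighbor in each $A_i$. We allow $I=\varnothing$. We call $Q$ the \emph{base} and the sets $A_i$ the \emph{covers}, and we put $\chi(\cS)=\chi(Q)$. A \emph{refinement} of $\cS$ is a system obtained by replacing the base and the covers with subsets. For $J\subseteq I$, the \emph{restriction} $\cS|J$ keeps the base and the covers indexed by $J$.

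For $y\in V(G)$ and $S\subseteq I$, let
$$Q[y,S]=\bigl\{x\in Q: S=\{i\in I: N(x)\cap A_i\subseteq N(y)\}\bigr\}.$$
As $S$ varies, these sets partition $Q$. Every non-empty subset of $Q[y,S]$ is the base of a refinement whose covers are $A_i\cap N(y)$ for $i\in S$ and $A_i\setminus N(y)$ for $i\notin S$. We say that it is obtained by \emph{splitting at $y$}.

An \emph{extension} of $\cS$ is formed as follows. Choose $z\in Q$, $S\subseteq I$, $E\subseteq Q\cap N(z)$, and a non-empty set $Q'\subseteq Q[z,S]\setminus N[z]$ in which every vertex has a neighbor in $E$. Split at $z$ with base $Q'$, and add $E$ as a new cover. We call $z$ the \emph{apex}, and say that it \emph{hits} the indices in $S$ and \emph{misses} those in $I\setminus S$.

A \emph{tower} over $\cS$ is a finite sequence of successive extensions starting from $\cS$, called steps $1,2,\ldots$. We take $I$ disjoint from $\NN$, and give the index $t$ to the cover added at step $t$. We write $z_t$ for the apex of step $t$, and $Q_t$ and $A_i^t$ for the base and the covers after step $t$, with $Q_0=Q$ and $A_i^0=A_i$. The definitions give:

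\sta{\label{st:tower} The apex $z_t$ is anticomplete to $Q_t$, and $Q_t$ contains all apexes and covers added after step $t$. If $z_t$ misses $i$, then $z_t$ is anticomplete to $A_i^t$. If $z_t$ hits $i$, then $z_t$ is complete to $A_i^t$, and $A_i^{t-1}\setminus N(z_t)$ is anticomplete to $Q_t$.}

This section is devoted to the following result.

\begin{theorem}\label{thm:tower}
For all $k,n\in\NN$, there is a constant $c_2\in\NN$ with the following property. Let $T\geq 1$, and let $\cS$ be a system with at most $k$ covers and $\chi(\cS)>2^{s^{c_2}}T$. Then some tower over $\cS$, with last base of chromatic number more than $T$, has steps $t_1<\cdots<t_n$ such that $z_{t_b}$ misses $t_a$ whenever $a<b$.
\end{theorem}

We record the steps of a tower in a rooted tree, in the manner of Erd\H{o}s and Rado \cite{ER}. After $t$ steps, the tree has nodes $0,1,\ldots,t$ and root $0$. For a set $S$ of indices, define the node $p(S)$ by starting at the root and moving to the least child outside $S$ for as long as there is one. If $S$ is the set hit by $z_{t+1}$, then $t+1$ is added as a child of $p(S)$. Thus $z_t$ misses all proper ancestors of $t$ other than the root, and hits all earlier siblings of $t$. By \eqref{st:tower}, we have:

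\sta{\label{st:siblings} After any step, the covers indexed by the children of a given node are all complete to the apex of its latest child. In particular, their union is stable.}

A \emph{joint} for step $t$ is a set $J_t=\{w_t\}\cup B_t$ such that:
\begin{enumerate}[(J1)]
\item $w_t\in Q_{t-1}$; if $t$ has no earlier sibling, then $B_t=\varnothing$, and otherwise $B_t\subseteq N(w_t)\cap A_{\rho(t)}^{t-1}$ for a specified earlier sibling $\rho(t)$ of $t$;
\item $J_t$ is disjoint from $A_t^t$, and every vertex of $A_t^t$ has a neighbor in $J_t$; and
\item $J_t$ is anticomplete to $Q_t$, and to $A_u^t$ for every earlier sibling $u$ of $t$.
\end{enumerate}
So any two vertices of $A_t^t$ are the ends of a path whose interior consists of at most three vertices of $J_t$.

To find joints, we need one result from the literature. For $z\in W\subseteq V(G)$, let $N_W^2(z)$ be the set of vertices at distance exactly two from $z$ in $G[W]$. For our graph $G$, the result reads as follows.

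\begin{theorem}[Scott and Seymour; see 3.10 in \cite{SSIV}]\label{thm:control}
Let $\kappa\geq 1$ and $W\subseteq V(G)$. If $\chi(N_W^2(z))\leq\kappa$ for every $z\in W$, then $\chi(W)\leq(2\ell-2)\kappa$.
\end{theorem}

\begin{lemma}\label{lem:joint}
Let $k,M\in\NN$, let $\tau\geq 1$, and put $\lambda=2^{k+M+1}(M+2)\ell^{M+2}$. Consider a tower with $t<M$ steps over a system with at most $k$ covers, and let $U\subseteq Q_t$ with $\chi(U)>\lambda\tau$. Then one can add a step $t+1$ with a joint, such that $\chi(Q_{t+1})>\tau$ and
$$Q_{t+1}\cup A_{t+1}^{t+1}\cup\{w_{t+1}\}\subseteq U.$$
\end{lemma}

\begin{proof}
Put $\tau'=(M+2)\ell\tau$. For a node $p$ and $W\subseteq U$, call $z\in W$ a \emph{$p$-center of $W$} if there is a set $S$ of indices with $p(S)=p$ and $\chi(N_W^2(z)\cap Q_t[z,S])>\tau'$. Let $U_0^p=U$, and let $U_{j+1}^p$ be the set of $p$-centers of $U_j^p$.

\sta{\label{st:deep} There is a node $p$ with $U_\ell^p\neq\varnothing$.}

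Otherwise, classify the vertices $z\in U$ by recording, for each node $p$, the largest $j$ with $z\in U_j^p$. There are at most $\ell^M$ classes. Let $W$ be a class, and let $j$ be its record at $p$. A $p$-center of $W$ would also be a $p$-center of $U_j^p$, and so would lie in $U_{j+1}^p$, which is disjoint from $W$. Hence $W$ has no $p$-center for any $p$. By Theorem~\ref{thm:control}, $\chi(W)\leq 2\ell\cdot 2^{k+M}\tau'$. Summing over the classes gives $\chi(U)\leq\lambda\tau$, and this contradiction proves \eqref{st:deep}.
\medskip

Fix such a node $p$, and write $U_j=U_j^p$. Suppose first that $p$ has no children. Take a $p$-center $z$ of $U$, with its set $S$. Extend with apex $z$, cover $N(z)\cap U$ and base $N_U^2(z)\cap Q_t[z,S]$. Then $\{z\}$ is a joint, as required.

Now suppose that $p$ has children, and let $A$ be the union of the covers $A_u^t$ over its children $u$. By \eqref{st:tower} and \eqref{st:siblings}, some apex $z$ is complete to $A$ and anticomplete to $Q_t$. Choose a path $x_0\dd x_1\dd\cdots\dd x_j$, with $j\in[\ell]$ as large as possible, such that:
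\begin{itemize}
\item $x_0\in A$, and $x_i\in U_{\ell+1-i}$ for all $i\in[j]$; and
\item no vertex of $A$ has two neighbors among $x_1,\ldots,x_j$.
\end{itemize}
By \eqref{st:deep}, there is such a path with $j=1$. If $j=\ell$ and $x\in A$ is a neighbor of $x_\ell$, then $z\dd x_0\dd\cdots\dd x_\ell\dd x\dd z$ is a hole of length $\ell+3$. So $j<\ell$.

The vertex $x_j$ is a $p$-center of $W=U_{\ell-j}$; let $S$ witness this. Since $p(S)=p$, all children of $p$ belong to $S$. Put
$$E^*=(N(x_j)\cap W)\setminus\{x_{j-1}\},\qquad Q^*=\bigl(N_W^2(x_j)\cap Q_t[x_j,S]\bigr)\setminus\bigcup_{i=0}^{j-1}N[x_i].$$
Every vertex of $Q^*$ has a neighbor in $E^*$, and $\chi(Q^*)>\tau'-2\ell\geq M\ell\tau$. For $1\leq i<j$ and a child $\rho$ of $p$, let
$$J(i,\rho)=\{x_i\}\cup(N(x_i)\cap A_\rho^t).$$

\sta{\label{st:blocked} Every $e\in E^*$ has a neighbor in one of the sets $J(i,\rho)$.}

Indeed, $e$ cannot be appended to the path. So either $e$ is adjacent to one of $x_0,\ldots,x_{j-1}$, or $e$ has a common neighbor in $A$ with one of $x_1,\ldots,x_j$. Adjacency to $x_0$ is an instance of the second possibility, and $e$ has no common neighbor with $x_j$. This proves \eqref{st:blocked}.
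\medskip

There are at most $M\ell$ sets $J(i,\rho)$. Hence one of them, $J=J(i,\rho)$, has the following property: if $E$ is the set of vertices in $E^*$ with a neighbor in $J$, and $Q'$ is the set of vertices in $Q^*$ with a neighbor in $E$, then $\chi(Q')>\tau$. Extend with apex $x_j$, hit set $S$, cover $E$ and base $Q'$. Then $t+1$ is a child of $p$, and $J$ satisfies (J1) and (J2).

It remains to check (J3). The vertex $x_i$ is anticomplete to $Q^*$. The set $J\setminus\{x_i\}$ lies in $A_\rho^t\setminus N(x_j)$, and so it is anticomplete to $Q'$ by \eqref{st:tower}. Finally, for an earlier sibling $u$ of $t+1$, we have $A_u^{t+1}\subseteq A\cap N(x_j)$. This set contains no neighbor of $x_i$. As $A$ is stable, it is anticomplete to $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Let $M=(2s+4)^n$, let $\lambda$ be as in Lemma~\ref{lem:joint}, and put
$$T_t=(2^M+\lambda)^{M-t}\beta T\qquad(0\leq t\leq M).$$
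Choose $c_2=c_2(k,n)$ so that $T_0\leq 2^{s^{c_2}}T$.

A \emph{position of height $t$} is a tower over $\cS$ with $t\leq M$ steps, a joint for each step, and $\chi(Q_t)>T_t$. A \emph{successor} is a position obtained by adding one step. It \emph{avoids} $X\subseteq V(G)$ if $Q_{t+1}\cup A_{t+1}^{t+1}\cup\{w_{t+1}\}$ is disjoint from $X$. Since $T_t\geq 2^M\beta+\lambda T_{t+1}$, Lemma~\ref{lem:joint} gives:

\sta{\label{st:avoid} If $\chi(X)\leq 2^M\beta$, then every position of height less than $M$ has a successor avoiding $X$.}

If the tree of some position has a node at depth $n$, then that node and its non-root ancestors are the required steps. Suppose this never happens. Then in every position of height $M$, some node has at least $2s+4$ children. The pairs $\{u,\rho(u)\}$ form a forest on these children. Hence there is a set $L$ of $s+2$ siblings such that $\rho(u)\notin L$ whenever $u\in L$ and $\rho(u)$ is defined. We call the position \emph{$L$-good} for every such $L$.

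Recursively, call a position of height less than $M$ \emph{$L$-good} if for every $X$ with $\chi(X)\leq\beta$, it has an $L$-good successor avoiding $X$.

\sta{\label{st:good} Every position is $L$-good for some $L\subseteq[M]$ with $|L|=s+2$.}

Take a counterexample of maximum height; this height is less than $M$. For each $L$, there is a set $X_L$ with $\chi(X_L)\leq\beta$ that no $L$-good successor avoids. By \eqref{st:avoid}, some successor avoids all the sets $X_L$. That successor is $L$-good for some $L$, a contradiction. This proves \eqref{st:good}.
\medskip

Fix $L$ for which the position of height $0$ is $L$-good. Consider an $L$-good position of height $t$. It can be continued to an $L$-good position of height $M$. So the members of $L\cap[t]$ are siblings, and $\rho$ maps none of them into $L$. For distinct $i,j\in L\cap[t]$, let $R$ be the union of the covers $A_u^t$ over the siblings $u$ of $i$ with $u\notin L$, and let $m=|L\setminus[t]|\leq s$. Let $\cP_{ij}$ be the family of all $m$-sized paths with one end in $A_i^t$, the other end in $A_j^t$, and interior in $Q_t\cup R$. By \eqref{st:siblings}, the vertices of these paths outside $Q_t$ lie in one stable set, which is the same for all $i,j$. In particular, each of the paths meets $Q_t$.

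\sta{\label{st:rich} In every $L$-good position of height $t$, each family $\cP_{ij}$ is $Q_t$-rich.}

We use downward induction on $t$. Let $\chi(X)\leq\beta$. If $t=M$, take a vertex of $Q_M\setminus X$ together with a neighbor in $A_i^M$ and a neighbor in $A_j^M$. Now let $t<M$, and pass to an $L$-good successor avoiding $X$. If $t+1\notin L$, then any member of the family $\cP_{ij}$ of the successor belongs to $\cP_{ij}$, and its intersection with $Q_t$ is disjoint from $X$.

Assume that $t+1\in L$. By induction and Lemma~\ref{lem:pair}, the families $\cP_{i,t+1}$ and $\cP_{t+1,j}$ of the successor have anticomplete members $P$ and $P'$. Join their ends $e,e'\in A_{t+1}^{t+1}$ by a path through at most three vertices of $J_{t+1}$. By (J3), $J_{t+1}$ is anticomplete to $(P\cup P')\setminus\{e,e'\}$. So the result is a path, and it is $m$-sized because $P$ and $P'$ are $(m-1)$-sized. Since $\rho(t+1)\notin L$, its interior lies in $Q_t\cup R$. Its intersection with $Q_t$ lies in $Q_{t+1}\cup A_{t+1}^{t+1}\cup\{w_{t+1}\}$, and so is disjoint from $X$. This proves \eqref{st:rich}.
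\medskip

Let $i<j$ be the two smallest members of $L$, and take an $L$-good position of height $j$. By \eqref{st:rich} and Lemma~\ref{lem:pair}, there are anticomplete $s$-sized paths $P,P'\in\cP_{ij}$. Join their ends in $A_i^j$ through $J_i$, and their ends in $A_j^j$ through $J_j$.

By (J3), $J_j$ is anticomplete to $(P\cup P')\setminus A_j^j$. Since $\rho(j)\neq i$, every vertex of $(P\cup P'\cup J_j)\setminus A_i^j$ lies in $Q_i$, or in $A_u^i$ for an earlier sibling $u$ of $i$. So this set is anticomplete to $J_i$, again by (J3). We have therefore built a hole of length more than $2^{s+1}>\ell$. This contradiction proves Theorem~\ref{thm:tower}.
\end{proof}

\section{Ticks}\label{sec:ticks}

A \emph{multicover} is a system $(Q;(A_i)_{i\in I})$ together with vertices $z_i$ $(i\in I)$, its \emph{apexes}, such that $z_i$ is complete to $A_i$, anticomplete to $Q$, and anticomplete to $A_j\cup\{z_j\}$ for all $j\neq i$. Refinements and restrictions of multicovers are multicovers, with the inherited apexes. A multicover is \emph{inside} a system $\cS$ if its apexes, covers and base all lie in the base of $\cS$.

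A \emph{link} of a system is a path whose ends lie in two different covers, and whose interior is non-empty and lies in the base. A \emph{span} of a multicover is a path between two different apexes that lies in the union of the apexes, the covers and the base. A multicover $\cM$ \emph{serves} a system $\cS$ if every span of $\cM$ is contained in a link of $\cS$ that has at most eight more vertices. This property passes to refinements and restrictions of $\cM$.

Our next objective is:

\begin{theorem}\label{thm:serve}
For all $k,n\in\NN$, there is a constant $c_3\in\NN$ with the following property. Let $T\geq 1$, and let $\cS$ be a system with index set $I$, where $|I|\leq k$ and $\chi(\cS)>2^{s^{c_3}}T$. Then there are a refinement $\cS'$ of $\cS$ with $\chi(\cS')>T$, a multicover $\cM$ inside $\cS$ with $n$ covers and the same base as $\cS'$, and a set $S\subseteq I$, such that:
\begin{itemize}
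\item the apexes of $\cM$ are anticomplete to the covers of $\cS'$ indexed by $I\setminus S$; and
\item $\cM$ serves $\cS|\{i,j\}$ for all distinct $i,j\in S$.
\end{itemize}
\end{theorem}

Two lemmas are needed. A \emph{tick} in a system $(Q;(A_i)_{i\in I})$ is a vertex $x\in Q$ together with a neighbor $a_i\in A_i$ of $x$ for each $i\in I$.

\begin{lemma}\label{lem:ticks}
For every $k\in\NN$, there is a constant $c_4\in\NN$ with the following property. Let $T\geq 1$, and let $\cT$ be a system with index set $I$, where $|I|=k$ and $\chi(\cT)>\ell^{c_4}T$. Then there are a refinement $\cT'=(Q';(A_i')_{i\in I})$ with $\chi(\cT')>T$, two ticks $(x;(a_i))$ and $(y;(b_i))$ in $\cT$, and a $K_4$-free graph $D$ on $I$, such that:
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item all vertices of both ticks are anticomplete to $Q'$;
\item each of $x,y$ is anticomplete to the other tick and to every $A_i'$; and
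\item for every stable set $J$ of $D$, the set $\{a_i,b_i:i\in J\}$ is stable and anticomplete to $\bigcup_{i\in J}A_i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We refine the system in rounds. Let $(Q;(A_i))$ be the current system, and assume that $\chi(Q)>(3k\ell)^{c_1}$. Apply Theorem~\ref{thm:thin} to the singletons of $Q$ with $h=3k\ell$, and then Lemma~\ref{lem:sample} with $\varepsilon=1/(3k)$. This gives a multiset $Y$ of $O((k\ell)^3)$ vertices of $Q$ such that every vertex of $G$ is adjacent to fewer than $|Y|/k$ of them. Thus for any $k$ vertices, some member of $Y$ is adjacent to none of them. It follows that there are $x\in Y$ and a subset of $Q$, of chromatic number at least $\chi(Q)/|Y|$, in which every vertex has a neighbor in each $A_i\setminus N(x)$.

Complete $x$ to a tick $(x;(a_i))$. Make this subset the base, delete $N[x]$ and all the sets $N(a_i)$ from it, and delete $N(x)$ from the covers. Then split at each $a_i$ in turn, always keeping a part of largest chromatic number. Now each $a_i$ is complete or anticomplete to each cover. Record the digraph on $I$ in which $i\to j$ when $a_i$ is complete to cover $j$. This ends the round.

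A round divides the chromatic number by at most a power of $\ell$ with exponent depending only on $k$. So for a suitable $c_4$, we can perform $2^{k^2}+1$ rounds and end with a refinement $\cT'$ satisfying $\chi(\cT')>T$. Two rounds record the same digraph. Let $(x;(a_i))$ be the tick of the earlier one and $(y;(b_i))$ the tick of the later one, and let $D$ be the underlying graph of the digraph. Each tick lies in the base and covers left by all earlier rounds, so (T1), (T2) and (T3) hold by construction.

If $D$ contains $K_4$, then there are distinct $i,j,g$ with $i\to j$, $i\to g$ and $j\to g$. But then $a_i$, $b_j$ and any vertex of $A_g'$ form a triangle. Hence $D$ is $K_4$-free.
\end{proof}

\begin{lemma}\label{lem:attach}
In the situation of Lemma~\ref{lem:ticks}, let $J\cup\{i,j\}$ be a stable set of $D$, where $i,j\notin J$ are distinct, and let $\cS$ be a system. Assume that:
\begin{itemize}
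\item the covers $i$ and $j$ of $\cT$ are subsets of two different covers of $\cS$; and
\item $\cT|J$ is a multicover inside $\cS$, whose apexes are anticomplete to the covers $i$ and $j$ of $\cT$.
\end{itemize}
Then every span of $\cT'|J$ is contained in a link of $\cS$ that has six more vertices.
\end{lemma}

\begin{proof}
Let $P$ be a span with ends $z_t$ and $z_u$. We show that
$$a_i\dd x\dd a_t\dd z_t\dd P\dd z_u\dd b_u\dd y\dd b_j$$
is induced. By (T1)--(T3), the six new vertices are anticomplete to the vertices of $P$ that are not apexes, and the only edges among them are the four displayed. The apexes are anticomplete to $x$ and $y$, which lie in the base of $\cT$, and to $a_i$ and $b_j$ by assumption. The only apex adjacent to $a_t$ is $z_t$, and the only apex adjacent to $b_u$ is $z_u$. So we have a path, and the two assumptions make it a link of $\cS$.
\end{proof}

Let $R(n)$ denote the least integer such that every $K_4$-free graph on $R(n)$ vertices has a stable set of size $n$.

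\begin{proof}[Proof of Theorem~\ref{thm:serve}]
Apply Theorem~\ref{thm:tower} with $2^kR(n+3)$ in place of $n$, leaving a last base large enough for one application of Lemma~\ref{lem:ticks}. Among the steps it provides, choose $R(n+3)$ whose apexes hit the same subset $S$ of $I$. By \eqref{st:tower}, the restriction $\cT$ of the last system to these steps is a multicover.

Apply Lemma~\ref{lem:ticks} to $\cT$, obtaining $\cT'$ with $\chi(\cT')>T$, and $D$. Take a stable set of $D$ of size $n+3$. Let $r<t<u$ be its three smallest members, and let $J$ consist of the others. Put $\cM=\cT'|J$. Let $\cS'$ consist of the base of $\cM$ and the covers indexed by $I$ in the last system of the tower. The first conclusion follows from \eqref{st:tower}.

For the second, let $i,j\in S$ be distinct. Apply Lemma~\ref{lem:attach} to the stable set $J\cup\{t,u\}$ and the system $(Q_u;A_t^u,A_u^u)$. It extends any span of $\cM$, by six vertices, to a path $P$ with ends $e\in A_t^u$ and $e'\in A_u^u$ and with interior in $Q_u$. Since $e\in Q_{t-1}$ and $e'\in Q_{u-1}$, we may choose a neighbor $a\in A_i^{t-1}$ of $e$ and a neighbor $b\in A_j^{u-1}$ of $e'$.

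As $e$ is adjacent to $z_t$, the vertex $a$ is not. So by \eqref{st:tower}, $a$ is anticomplete to $Q_t$, which contains $P\setminus\{e\}$. In the same way, $b$ is anticomplete to $Q_u$. Both $b$ and $e$ are adjacent to $z_t$, so they are non-adjacent. Both $a$ and $b$ are adjacent to $z_r$, so they are non-adjacent as well. Hence $a\dd e\dd P\dd e'\dd b$ is a link of $\cS|\{i,j\}$, and it has eight more vertices than the span.
\end{proof}

\section{Spans}\label{sec:spans}

We now turn two links into one span.

\begin{theorem}\label{thm:double}
For every integer $q\geq 2$, there is a constant $c_5\in\NN$ with the following property. Let $T\geq 1$, let $m\in\{0,\ldots,s\}$, and let $\cM$ be a multicover with $R(42q)$ covers and $\chi(\cM)>\ell^{c_5}T$. Assume that whenever we restrict $\cM$ to $q$ covers and take a refinement of chromatic number more than $T$, the result has an $m$-sized link. Then $m<s$, and $\cM$ has a span with at least $2^{m+1}$ and at most $2\cdot 10^{m+1}+7$ vertices.
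\end{theorem}

\begin{proof}
Let $\nu=O(\ell^3)$ bound the size of the multiset in Lemma~\ref{lem:sample} for $\varepsilon=1/20$. For a suitable $c_5$, Lemma~\ref{lem:ticks} gives a refinement of $\cM$ whose base $Q$ satisfies
$$\chi(Q)>2^{42q}(\nu+1)(T+\beta),$$
together with a tick $(x;(a_i))$ and a graph $D$. Restrict this refinement to a stable set $J$ of $D$ of size $42q$, and call the result $(Q;(A_i)_{i\in J})$, with apexes $z_i$. For distinct $i,j\in J$, let $F_{ij}$ be the path $z_i\dd a_i\dd x\dd a_j\dd z_j$. Its interior is anticomplete to $Q$, to all the covers $A_g$ with $g\in J$, and to all other apexes.

An $m$-sized link with ends in $A_i$ and $A_j$ forms a hole together with $F_{ij}$. There is such a link for some $i,j\in J$, so $2^m<\ell$ and $m<s$.

\sta{\label{st:twolinks} The system $(Q;(A_i)_{i\in J})$ has two anticomplete $m$-sized links whose ends lie in four different covers.}

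For each $v\in Q$ and $i\in J$, fix a neighbor $f_i(v)\in A_i$ of $v$. For $J'\subseteq J$ with $|J'|=q$, and $Q'\subseteq Q$ with $\chi(Q')>T+\beta$, let $\cP(J',Q')$ be the family of $m$-sized links of $(Q';(f_i(Q'))_{i\in J'})$. By the assumption of the theorem, this family is $Q$-rich.

Fix $J_1\subseteq J$ with $|J_1|=q$, and let $P$ be a random member of $\cP(J_1,Q)$. Let $\mu$ be the distribution of a uniformly chosen end of $P$, and take $Y$ from Lemma~\ref{lem:sample} with $\varepsilon=1/20$. For $y\in Y$ and $J'\subseteq J$ with $|J'|=2q$, put
$$Z(y,J')=\{v\in Q: f_i(v)\in N(y)\text{ for all }i\in J'\}.$$

Suppose that some $Z=Z(y,J')$ has $\chi(Z)>T+\beta$. Partition $J'$ into sets $K,K'$ of size $q$. All members of $\cP(K,Z)$ and $\cP(K',Z)$ have their ends in the stable set $N(y)$. So \eqref{st:twolinks} follows from Lemma~\ref{lem:pair}.

We may therefore assume that no $Z(y,J')$ is that large. Then the set $Q^*$ of vertices of $Q$ lying in no $Z(y,J')$ satisfies $\chi(Q^*)>2^{42q}(T+\beta)$. For $v\in Q^*$, we have
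$$\sum_{i\in J}\frac{|Y\cap N(f_i(v))|}{|Y|}<2q,$$
so fewer than $40q$ terms of this sum are at least $1/20$. Hence at least $q$ indices $i\in J\setminus J_1$ satisfy $\mu(N(f_i(v)))\leq 1/10$. By the pigeonhole principle, there are $J_2\subseteq J\setminus J_1$ of size $q$ and $Q'\subseteq Q^*$ with $\chi(Q')>T+\beta$ such that this inequality holds for all $i\in J_2$ and $v\in Q'$.

Let $P'$ be a random member of $\cP(J_2,Q')$, independent of $P$. Given $P'$, each of its ends is adjacent to an end of $P$ with probability at most $1/5$. Combining this with Lemma~\ref{lem:pair}, the paths $P$ and $P'$ are anticomplete with probability at least $4/5-2/5>0$. This proves \eqref{st:twolinks}.
\medskip

Let $P,P'$ be as in \eqref{st:twolinks}, where $P$ runs from $A_g$ to $A_i$ and $P'$ runs from $A_j$ to $A_h$. Then $\{z_g\}\cup P\cup F_{ij}\cup P'\cup\{z_h\}$ is a span with $|P|+|P'|+7$ vertices, as required.
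\end{proof}

\section{Stacks}\label{sec:end}

If every multicover of large chromatic number were served by another one with enough covers and comparable chromatic number, then iterating Theorem~\ref{thm:double} would finish the proof. When this fails, we keep the multicover that is not served and start again inside its base. The absence of triangles limits the number of restarts. Here is the main theorem once more.

\begin{mainagain}
There is a constant $C\in\NN$ such that for every integer $\ell\geq 4$, every triangle-free graph $G$ with no hole of length more than $\ell$ satisfies $\chi(G)\leq 2^{(\log \ell)^{C}}$.
\end{mainagain}

\begin{proof}
Put $q_1=13$, and for $r\in[3]$, put
$$n_r=R(42q_r),\qquad q_{r+1}=32R(n_r)+3.$$
Let $k=q_1+q_2+q_3+q_4$. Choose an absolute constant $c\in\NN$ such that $\Lambda=2^{s^c}$ is at least each of the following: the factor $2^{s^{c_3}}$ in Theorem~\ref{thm:serve} for $k$ and $n=q_4$; the factor $\ell^{c_4}$ in Lemma~\ref{lem:ticks} for $k$; and the factors $\ell^{c_5}$ in Theorem~\ref{thm:double} for $q\in\{q_1,q_2,q_3\}$.

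We define \emph{$r$-stacks} for $0\leq r\leq 4$. They are systems whose index sets are divided into \emph{blocks} $I_1,\ldots,I_r$ with $|I_a|=q_a$. The $0$-stack $\cS_0$ has base $V(G)$ and no covers. For $r\leq 3$, a \emph{sequel} of an $r$-stack $\cS$ is a pair $(\cS',\cM)$ such that:
\begin{itemize}
\item $\cS'$ is a refinement of $\cS$;
\item $\cM$ is a multicover inside $\cS$ with the same base as $\cS'$; and
\item in each block of $\cS'$, all but at most one of the covers are anticomplete to the set of apexes of $\cM$.
\end{itemize}
The \emph{width} of the sequel is the number of covers of $\cM$, and its chromatic number is $\chi(\cM)$. A sequel of width $q_{r+1}$ is regarded as an $(r+1)$-stack, in which the covers of $\cM$ form the last block. It is \emph{$T$-stuck} if $\cS$ has no sequel $(\cS'',\cM'')$ of width $n_{r+1}$ and chromatic number more than $T$ such that $\cM''$ serves $\cM$; we use this notion only for $r\leq 2$.

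For $T\geq 1$ and $0\leq r\leq 3$, a \emph{$T$-chain} is a sequence $\cS_0,\ldots,\cS_r$ in which each $\cS_a$ with $a\geq 1$ is a $T$-stuck sequel of $\cS_{a-1}$ of width $q_a$. We write $\cM_a$ for the multicover $\cS_a|I_a$. A $T$-chain is also a $T'$-chain for every $T'\geq T$.

\sta{\label{st:sequel} If $\cS_0,\ldots,\cS_r$ is a $T$-chain with $\chi(\cS_r)>\Lambda T$, then $\cS_r$ has a sequel of width $q_{r+1}$ and chromatic number more than $T$.}

Apply Theorem~\ref{thm:serve} to $\cS_r$ with $n=q_4$, obtaining $\cS'$, $\cM$ and $S$. If $S$ meets each block at most once, then $\cS'$ and a restriction of $\cM$ form the required sequel. Otherwise, let $a$ be least with $|S\cap I_a|\geq 2$. Then $\cM$ serves $\cM_a$. By the choice of $a$, the first $a-1$ blocks of $\cS'$ and a restriction of $\cM$ to $n_a$ covers form a sequel of $\cS_{a-1}$. This is impossible because $\cS_a$ is $T$-stuck, and \eqref{st:sequel} follows.

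\sta{\label{st:three} If $\cS_0,\ldots,\cS_3$ is a $T$-chain, then $\chi(\cS_3)\leq\Lambda^2T$.}

Suppose otherwise. By \eqref{st:sequel}, $\cS_3$ has a sequel of width $q_4$, and so we obtain a $4$-stack $\cT$ with $\chi(\cT)>\Lambda T$. Apply Lemma~\ref{lem:ticks} to $\cT$, obtaining $\cT'$ with $\chi(\cT')>T$, and $D$. For $a\in[4]$, let $W_a$ be the set of $i\in I_a$ such that the cover $i$ of $\cT$ is anticomplete to the apexes of all later blocks. Then $|W_a|\geq q_a-3$.

Let $1\leq a<b\leq 4$. No stable set of $D$ consists of two members of $W_a$ and a set $J\subseteq I_b$ of size $n_a$. Indeed, $\cT|J$ is inside $\cM_a$, so Lemma~\ref{lem:attach} would show that $\cT'|J$ serves $\cM_a$. Together with the first $a-1$ blocks of $\cT'$, this would give a sequel of $\cS_{a-1}$ showing that $\cS_a$ is not $T$-stuck.

Consequently, for every $U\subseteq W_b$ with $|U|\geq 2R(n_a)$, at most three members of $W_a$ have fewer than $|U|/4$ neighbors in $U$ in the graph $D$. For among four such members, two would be non-adjacent. They would have more than $R(n_a)$ common non-neighbors in $U$, and these would include a stable set of size $n_a$.

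Since $|W_1|\geq 10$, some $i_1\in W_1$ is adjacent in $D$ to at least a quarter of each of $W_2,W_3,W_4$. Replace these three sets with their intersections with the neighborhood of $i_1$. In the same way, choose $i_2\in W_2$ and shrink $W_3$ and $W_4$, and then choose $i_3\in W_3$ and shrink $W_4$. These choices are possible because, for $b\geq 2$, the set $W_b$ still has at least $2R(n_{b-1})>6$ members after being shrunk at most twice. Any remaining $i_4\in W_4$ completes a $K_4$ in $D$. This contradiction proves \eqref{st:three}.
\medskip

Put $L_3=\Lambda^2$, and $L_r=\Lambda(\Lambda L_{r+1})^{s+1}$ for $r=2,1,0$.

\sta{\label{st:chain} If $\cS_0,\ldots,\cS_r$ is a $T$-chain, then $\chi(\cS_r)\leq L_rT$.}

We use downward induction on $r$; the case $r=3$ is \eqref{st:three}. Let $r\leq 2$, and put $T_m=(\Lambda L_{r+1})^mT$. We prove the following by induction on $m\in\{0,\ldots,s+1\}$: if $(\cS',\cM)$ is a sequel of $\cS_r$ of width $q_{r+1}$ and $\chi(\cM)>T_m$, then $m\leq s$ and $\cM$ has an $m$-sized link.

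For $m=0$, take a vertex of the base and neighbors of it in two covers. Assume the statement for some $m\leq s$, and let $(\cS',\cM)$ be a sequel of width $q_{r+1}$ with
$$\chi(\cM)>T_{m+1}=L_{r+1}\cdot\Lambda T_m.$$
By \eqref{st:chain} for $r+1$, this sequel is not $(\Lambda T_m)$-stuck. So $\cS_r$ has a sequel $(\cS'',\cM'')$ of width $n_{r+1}$ such that $\chi(\cM'')>\Lambda T_m$ and $\cM''$ serves $\cM$.

Every refinement of a restriction of $\cM''$ to $q_{r+1}$ covers is again part of a sequel of $\cS_r$, obtained by shrinking the base of $\cS''$. By the statement for $m$, Theorem~\ref{thm:double} applies to $\cM''$ with $T_m$ in place of $T$. Hence $m+1\leq s$, and $\cM''$ has a span with between $2^{m+1}$ and $2\cdot 10^{m+1}+7$ vertices. Since $\cM''$ serves $\cM$ and $2\cdot 10^{m+1}+15\leq 10^{m+2}$, this span is contained in an $(m+1)$-sized link of $\cM$. The induction on $m$ is complete.

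The case $m=s+1$ says that $\cS_r$ has no sequel of width $q_{r+1}$ and chromatic number more than $T_{s+1}$. By \eqref{st:sequel}, $\chi(\cS_r)\leq\Lambda T_{s+1}=L_rT$. This proves \eqref{st:chain}.
\medskip

Finally, \eqref{st:chain} with $r=0$ and $T=1$ gives
$$\chi(G)\leq L_0=\Lambda^{O(s^3)}=2^{O(s^{c+3})}.$$
Since $s\leq(\log\ell)^2$ and $\log\ell\geq 2$, this is at most $2^{(\log\ell)^C}$ for an absolute constant $C$.
\end{proof}

\end{document}
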